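# Rationally connected symplectic manifolds: fundamental groups and blow-downs

Claude

*Autonomous unpublished manuscript*

**Abstract.** A closed symplectic manifold is rationally connected if it has a nonzero genus zero Gromov–Witten invariant with two point insertions. We show that every finite group is the fundamental group of such a manifold, answering a question of Pieloch. We also show that rational connectedness is not preserved by symplectic blow-down in any even real dimension at least eight. This disproves the birational invariance conjectured by Hu, Li and Ruan. The examples come from blowing up the graph of a non-holomorphic map from a rational variety to a non-uniruled one.

## 1. Introduction

All Gromov–Witten invariants below count connected curves of genus zero. Following [HLR, HR], a closed symplectic manifold is *$k$-point rationally connected* if it has a nonzero invariant, possibly with descendants, with $k$ point insertions. It is *strongly* so if the invariant can be chosen primary. *Rationally connected* means the case $k=2$.

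### Previous results

Rationally connected projective manifolds are simply connected [Cam]. Pieloch [P] proved that a symplectic manifold with a nonzero primary invariant with two point insertions has finite fundamental group. He asked whether this group can be nontrivial [P, Question 1.4].

Hu, Li and Ruan [HLR] proved that uniruledness, the one-point condition, is invariant under symplectic blow-up and blow-down. Chen, Du and Hu [CDH] extended this to weighted blow-ups of orbifolds. The introduction of [HLR] proposes the same statement for rational connectedness, and the problem is raised again in [HR], [LiR, §3.4] and [T]. It holds in real dimension four (see [LiR]), and blow-up formulas give positive results for special centres [Hu, Lai, HR].

More recently, Iritani [I] proved a decomposition of the quantum cohomology of a projective blow-up, and Cai [Cai] extended it to symplectic blow-ups. To my knowledge, both problems have remained open.

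### New results

Say that a closed symplectic manifold has **property (N)** if its point class is not nilpotent in small quantum cohomology. Precisely, for every $k\ge2$ some invariant $\langle \mathrm{pt},\dots,\mathrm{pt},a\rangle_\beta$, with $k$ points and with the modulus in $\overline M_{0,k+1}$ fixed, is nonzero. This implies strong rational connectedness, and $k$-point rational connectedness for all $k$ (Lemma 6.1).

**Theorem A.** *For every finite group $G$ and every $r\ge6$, there is a closed symplectic manifold of real dimension $2r$ with fundamental group $G$ and property (N). In particular, it has a nonzero primary invariant $\langle \mathrm{pt},\mathrm{pt},a\rangle_\beta$.*

**Theorem B.** *For every $r\ge4$, there is a simply connected projective manifold $X$ of complex dimension $r$, with a Kähler form and a connected symplectic submanifold $S$ of real codimension four, such that:*

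1. *every invariant of $X$ with two point insertions vanishes, with or without descendants;*
2. *the symplectic blow-up of $X$ along $S$ has property (N).*

*Hence, for each $k\geq2$, $k$-point rational connectedness is not a birational cobordism invariant in real dimension $2r\ge8$. The strong version fails for $k=2$ when $r\ge4$, and for all $k\ge2$ when $r\ge5$.*

Both theorems follow from one construction.

**Theorem C.** *Let $n\ge2$. Let $Z$ be a smooth projective $n$-fold with a birational morphism $\rho:Z\to\mathbb P^n$. Let $B$ be a smooth projective $n$-fold that is not uniruled, with $c_1(B)$ divisible by $n-1$ on $\pi_2(B)$. Let $f:Z\to B$ be a $C^\infty$ map of degree $d\ne0$.*

*Then for $K\gg0$ the graph $S$ of $f$ is symplectic in the Kähler manifold $X=(Z\times B,\,K\omega_Z+\omega_B)$, and a small symplectic blow-up $P$ of $X$ along $S$ has property (N).*

Birational invariance in real dimension six remains open. Our centres are not complex submanifolds, so the results do not decide Kollár's conjecture on symplectic deformations of rationally connected projective varieties.

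### Method

Chen, Du and Wang [CDW] reconstruct the Gromov–Witten theory of a blow-up by inverting a triangular system that comes from degeneration to the normal cone. Their work builds on [MP, HLR, CDH]. In their reconstruction the embedding of the centre enters only through cohomological data. This suggests choosing a centre whose restriction map in cohomology could never come from a holomorphic embedding.

In Section 4 we solve the triangular system for one-point invariants in low degree. It shows that a general point of $P$ is joined to the exceptional divisor by $d$ curves, counted with sign. In Section 5 we combine this with the invertibility of a Seidel element to exhibit a multiple of the point class with nonzero trace.

The use of Seidel elements together with blow-ups to find point invariants goes back to McDuff [M]. The comparison of the Barlow surface with a rational surface goes back to Ruan [R].

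## 2. Tools

Cohomology has rational coefficients, and $\deg$ denotes real degree. We use the absolute and relative symplectic invariants of [LR, HLR]. (Pieloch uses the Cieliebak–Mohnke construction. We do not address the comparison of virtual techniques.) We rely on the following known results.

**(G1) Axioms.** The invariants are deformation invariant and satisfy the dimension, unit, divisor and splitting axioms. In Section 6 we also use the product formula [HS]: the Gromov–Witten class of a product, in $H^*(\overline M_{0,k})$, is the cup product of the classes of the factors.

**(G2) Geometric computation.** Represent the insertions by cycles and fix an admissible almost complex structure. If no stable map, absolute or relative, meets the cycles, then the invariant vanishes. If the constrained moduli space consists of finitely many regular simple spheres, then the primary invariant is their signed count.

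**(G3) Degeneration** [LR], [HLR, §3]. Cut a manifold along the boundary of a tubular neighbourhood of a symplectic submanifold, obtaining two pieces that meet along a divisor $E$. Each invariant is then a sum over bipartite trees.

- A vertex carries a curve class in one piece and some of the markings. It contributes a relative invariant of that piece.
- An edge carries a contact order. It contributes that order as a factor, and the Künneth decomposition of the diagonal of $E$ as relative insertions.
- The images of the vertex classes in the original manifold add up to the given class, and one divides by the automorphisms of the tree.

**(G4) Fibre invariants** [HLR, §§5, 7], [CDH, Theorem 5.29]. Let $N\to S$ have complex rank $n$. Let $Y=\mathbb P(N\oplus\mathbb C)$, with zero section $\iota:S\to Y$ and divisor at infinity $E=\mathbb P(N)$. Let $\zeta\in H^2(E)$ be the hyperplane class. For homogeneous $\theta,\theta'\in H^*(S)$ and $0\le k\le n-1$, consider
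$$\big\langle\tau_j(\iota_*\theta')\,\big|\,(m,\theta\zeta^k)\big\rangle^{Y,E}_{m[\text{line}]}.$$
This vanishes if $\deg\theta+\deg\theta'>\dim_{\mathbb R}S$. If $\deg\theta+\deg\theta'=\dim_{\mathbb R}S$, it equals $\frac{m^k}{(m!)^n}\int_S\theta'\theta$ when $j=nm-1-k$, and vanishes otherwise.

**(G5) Seidel's theorem** [Sei], [LMP], [MS, Chapters 8, 11]. Suppose $M^{2n}$ has no spherical class with $2-n\le c_1<0$. For a Hamiltonian fibration over $S^2$ with fibre $M$, count the sections through two cycles lying in two different fibres. For generic data, the zero-dimensional constrained moduli spaces consist of finitely many regular sections without bubbles. The resulting operator on $QH^*(M)$ is quantum multiplication by an invertible even element.

## 3. The blow-up as a fibration

We keep the hypotheses of Theorem C until the end of Section 5.

Choose a closed subvariety $W\subset\mathbb P^n$ of codimension at least two over whose complement $\rho$ is an isomorphism. Put $Z^\circ=\rho^{-1}(\mathbb P^n\setminus W)$. A *line in $Z^\circ$* is the preimage of a line that misses $W$.

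Since $B$ is not uniruled, its rational curves cover a set of measure zero. By Sard's theorem we can fix $b\in B$ such that:

- $b$ lies on no rational curve;
- $b$ is a regular value of $f$;
- $f^{-1}(b)\subset Z^\circ$.

Fix $z_1\in f^{-1}(b)$. Take $\omega_Z$ and $\omega_B$ integral, and change $\omega_B$ within its Kähler class so that it is flat near $b$. For $K\gg0$, the restriction of $\Omega=K\omega_Z+\omega_B$ to $S\cong Z$ tames the complex structure of $Z$. In particular $S$ is symplectic.

### A fibred form

Let $\pi:X\to Z$ be the projection and let $N=f^*TB$. Choose a smooth family of Darboux charts of $B$ centred at the points $f(z)$, equal to the flat holomorphic chart at $z=z_1$. They identify a neighbourhood of $S$ with a disc bundle in $N$.

A unitary connection gives a closed coupling form $\eta_N$ on $N$. It is standard on the fibres and restricts to zero on the zero section. The closed form $\omega_B-\pi^*f^*\omega_B-\eta_N$ therefore restricts to zero on the fibres and on the zero section. By the radial homotopy formula it equals $d\nu$, where $\nu$ restricts to zero on the fibres.

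Let $\chi$ be a cutoff function equal to $1$ near $S$. For $0\le s\le1$, the forms $\omega_B-s\,d(\chi\nu)$ restrict to $\omega_B$ on each fibre of $\pi$, and to $f^*\omega_B$ on $S$. So for $K\gg0$ all the forms $\Omega-s\,d(\chi\nu)$ are symplectic, and $S$ is symplectic for each of them.

By deformation invariance we may construct the blow-up using $s=1$. Near $S$ this form is the standard model $\pi^*(\Omega|_S)+\eta_N$. Cutting by the fibrewise circle action gives two degenerations:
$$X\rightsquigarrow P\cup_E Y,\qquad P\rightsquigarrow P\cup_E\widetilde Y. \tag{1}$$
Here $E=\mathbb P(N)$, $Y=\mathbb P(N\oplus\mathbb C)$ and $\widetilde Y=\mathrm{Bl}_SY$. We call $Y$ and $\widetilde Y$ the *caps*. The manifolds $P,Y,\widetilde Y$ are Hamiltonian fibrations over $Z$, with fibres $\mathrm{Bl}_{\rm pt}B$, $\mathbb P^n$ and $\mathrm{Bl}_{\rm pt}\mathbb P^n$.

Let $i:M\to P$ be the fibre over $z_1$, and put $E_M=E\cap M$. By our choice of chart, $M$ is a Kähler blow-up of $B$ at $b$. Since $b$ lies on no rational curve, we have:

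> (★) Every connected union of holomorphic rational curves in $M$ that meets $E_M$ is contained in $E_M$.

Call an almost complex structure *fibred* if it is tame on the fibres and makes the projection to $Z$ holomorphic. Such a structure is tame once $K$ is large enough, and increasing $K$ is a deformation. Fibred structures are sections of a bundle with contractible fibres, so they can be prescribed over a point or a line of $Z$.

For the relative invariants in (1) we use fibred structures. On the caps and near $E$ they are induced by the unitary connection. On $M$ we use the integrable structure. We fix an integer $K$ large enough for these choices.

### Notation

Let $p:P\to X$ be the blow-down map, and let $e$ be the class of a line in $E_M$. Thus $E\cdot e=-1$, and the symplectic class of $P$ is $[\Omega_P]=p^*[\Omega]-\epsilon[E]$ with $\epsilon>0$. A class $\beta\in H_2(P)$ is determined by $p_*\beta$ and $E\cdot\beta$.

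Let $h$ be the pullback of the hyperplane class of $\mathbb P^n$ to any of our spaces. We call $h\cdot\beta$ the *degree* of $\beta$. For fibred structures every stable map has nonnegative degree. A stable map of degree zero that meets a fibre over $Z^\circ$ lies in that fibre.

Let $L\subset Z^\circ$ be a line missing $f^{-1}(b)$. The sphere $L\times\{b\}$ misses $S$. Write $F$ for its class, in $X$ or in $P$, and $\varphi$ for its Poincaré dual. Then
$$h\cdot F=1,\qquad E\cdot F=0,\qquad c_1(F)=n+1,\qquad c_1(e)=n-1.$$

## 4. Solving the triangular system in low degree

Choose a homogeneous basis $\{\theta_a\}$ of $H^*(S)$ containing $1$ and the point class, with dual basis $\{\theta^a\}$. The classes $\theta_a\zeta^k$ with $0\le k\le n-1$ form a basis of $H^*(E)$. Let $\{\gamma^{a,k}\}$ be its dual basis. The element dual to the point class of $E$ is $1$.

We study relative invariants
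$$R=\big\langle\sigma,[p^*\alpha]\,\big|\,(m_1,\gamma^{a_1,k_1}),\dots,(m_l,\gamma^{a_l,k_l})\big\rangle^{P,E}_\beta,\qquad l\ge1. \tag{2}$$
Square brackets mark an insertion that may be absent. The class $\alpha\in H^*(X)$ has even degree at least four. We require either $\sigma=\mathrm{pt}$ and $h\cdot\beta\le1$, or $\sigma=\varphi$ and $h\cdot\beta=0$. One such invariant is
$$R_0=\langle\mathrm{pt}\,|\,(1,1)\rangle^{P,E}_{F-e}.$$
We call an invariant (2) *special* if its data are those of $R_0$.

**Proposition 4.1.** *We have $R_0=d$, and every non-special invariant (2) vanishes.*

Following [HLR] and [CDW, §5], associate to $R$ the absolute invariant
$$I(R)=\Big\langle\sigma,[\alpha],\prod_{s=1}^l\tau_{j_s}(\iota_*\theta^{a_s})\Big\rangle^X_{p_*\beta},\qquad j_s=nm_s-1-k_s,$$
where $\iota:S\to X$ is the inclusion. Note that $j_s$ determines both $m_s$ and $k_s$.

**Lemma 4.2.** *$I(R_0)=d$, and $I(R)=0$ for non-special $R$.*

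*Proof.* Use the product complex structure on $X$. A connected union of rational curves that meets $Z\times\{b\}$ lies in $Z\times\{b\}$. Represent $\varphi$ by $L\times\{b\}$, and represent $\mathrm{pt}$ by $(z,b)$ with $z\in Z^\circ$ general.

In degree zero, a stable map meeting either cycle is constant, so it misses $S$. Since $l\ge1$, we get $I(R)=0$.

In degree one, a stable map through $(z,b)$ that meets $S$ has as its image one of the finitely many lines joining $z$ to $f^{-1}(b)$ in $Z\times\{b\}$. These lines lie in $Z^\circ$ because $z$ is general. A generic cycle for $\alpha$ misses them, and so does a generic cycle of positive codimension in $S$. Hence $I(R)=0$ unless $p_*\beta=F$, the class $\alpha$ is absent, and every $\theta^{a_s}$ equals $1$.

In that case the dimension constraint reads
$$(l-1)(n-1)+\sum_s j_s=0. \tag{3}$$
So $l=1$ and $j_1=0$, which says that $R$ is special.

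The lines above are regular. Near them, the lines through $(z,b)$ sweep out $Z\times\{b\}$ once. Therefore $I(R_0)=[Z\times\{b\}]\cdot[S]=d$. ∎

Put $w(\beta)=\Omega(p_*\beta)\in\mathbb Z$. If $\beta$ is represented by a relative stable map with at least one contact point, then
$$w(\beta)=\Omega_P(\beta)+\epsilon\,E\cdot\beta>0.$$
So we need only consider invariants (2) with $w(\beta)>0$. Define the *complexity* of $R$ to be
$$\Big(w(\beta),\ \text{number of }\alpha\text{-insertions},\ l,\ \sum_s\deg\theta_{a_s}\Big)\in\mathbb N^4,$$
ordered lexicographically.

Apply (G3) to $I(R)$, using the first degeneration in (1). Put $\sigma$ on $P$ and the descendant insertions on $Y$. The class $\alpha$ becomes $p^*\alpha$ on $P$ and the pullback of $\alpha|_S$ on $Y$. In each term, let $v_0$ be the vertex carrying $\sigma$. There is at least one cap vertex, so $v_0$ has an edge. All vertices have nonnegative degree, so the invariant at $v_0$ is again of the form (2).

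The next lemma is the form of triangularity that we need.

**Lemma 4.3.** *We have $I(R)=C_RR+\Sigma$, where $C_R\ne0$ and $C_{R_0}=1$. In each term of $\Sigma$, the invariant at $v_0$ has smaller complexity than $R$.*

*Proof.* The class of a cap vertex projects to an effective class of $S\cong Z$. Its $\Omega$-area is nonnegative, and is zero only for a fibre class. Every vertex on $P$ has $w>0$. So $w$ drops at $v_0$ unless $v_0$ is the only vertex on $P$ and all cap vertices have fibre class. Assume this. Since the graph is a tree, each cap vertex then has exactly one edge.

If $\alpha$ lies on a cap vertex, the complexity drops. Assume it does not.

A cap vertex with contact order $m$ and no marking has complex virtual dimension $2n-2+nm$. This exceeds $\dim_{\mathbb C}E=2n-1$, so such a vertex contributes zero. Thus each cap vertex carries a descendant insertion, and $v_0$ has at most $l$ edges. If it has fewer, the complexity drops.

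Otherwise the cap vertices contribute
$$\big\langle\tau_{j_s}(\iota_*\theta^{a_s})\,\big|\,(m'_s,\theta_{a'_s}\zeta^{k'_s})\big\rangle,\qquad s=1,\dots,l.$$
By (G4), a nonzero term has $\deg\theta_{a'_s}\le\deg\theta_{a_s}$ for all $s$. If one inequality is strict, the complexity drops. If all are equalities, (G4) forces $(m'_s,a'_s,k'_s)=(m_s,a_s,k_s)$. This leaves the single term $C_RR$, with
$$C_R=\pm\prod_s\frac{m_s^{k_s+1}}{(m_s!)^n}.$$
The sign comes from odd classes, so $C_{R_0}=1$. ∎

**Lemma 4.4.** *In either degeneration in (1), consider the terms of total degree one in which some vertex $v_0$ on $P$ contributes $R_0$.*

1. *Trees with more than two vertices contribute zero in total.*
2. *In a tree with two vertices, the cap vertex has one contact, of order one, constrained by the point class of $E$. If this point is placed in $E_M$, all the constrained cap curves lie in the fibre over $z_1$.*

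*Proof.* All vertices other than $v_0$ have degree zero. The unique neighbour $v_1$ of $v_0$ has the relative insertion dual to $1$, which is the point class of $E$. Place this point in $E_M$. Then all constrained curves at $v_1$ lie over $z_1$. This proves part 2.

Suppose that $v_1$ has another edge, leading to a vertex $v_2$ on $P$. Fix the insertions on all other edges. The invariant at $v_1$ is then a linear function of the insertion on this edge. By (G2) it vanishes on classes dual to cycles that miss $E_M$. By duality, these classes form the kernel of $H^*(E)\to H^*(E_M)$.

Consequently, summing over the Künneth components on this edge gives $v_2$ a relative insertion dual to a cycle in $E_M$. A degree zero relative stable map meeting this cycle projects to a connected union of rational curves in $M$ that meets $E_M$. By (★) its class is $ke$ with $k\ge0$. This class has nonpositive intersection number with $E$, which is impossible because $v_2$ has a contact point. So the invariant at $v_2$ vanishes. ∎

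*Proof of Proposition 4.1.* We use induction on complexity.

If $R$ is special, all terms of $\Sigma$ vanish by induction. Lemmas 4.2 and 4.3 give $R_0=d$.

Let $R$ be non-special. By induction, the only terms of $\Sigma$ that can survive have $R_0$ at $v_0$. By Lemma 4.4 we need only consider trees with two vertices. The cap vertex then has the class of a line in the fibre over $z_1$, so $p_*\beta=F$. It carries all insertions other than $\sigma$.

Classes of positive degree pulled back from $S$ can be represented away from that fibre. So the term vanishes unless $\alpha$ is absent and every $\theta^{a_s}$ equals $1$. In that case the dimension constraint at the cap vertex is
$$3n-2+l=(2n-1)+ln+\sum_sj_s.$$
This is (3), and it would force $R$ to be special. Hence $\Sigma=0$, and $C_RR=I(R)=0$. ∎

We now return to absolute invariants.

**Proposition 4.5.** *Let $\beta\in H_2(P)$ satisfy $E\cdot\beta\ne0$. Suppose that $\sigma=\mathrm{pt}$ and $h\cdot\beta\le1$, or that $\sigma=\varphi$ and $h\cdot\beta=0$. Let $a\in H^*(P)$ have even degree at least four. Then $\langle\sigma,[a]\rangle^P_\beta=0$, with the single exception*
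$$\langle\mathrm{pt}\rangle^P_{F-e}=d.$$

*Proof.* By linearity, $a$ is either a pullback $p^*\alpha$ or a pushforward from $E$. Use the second degeneration in (1). Put $\sigma$ on $P$. If $a$ is a pushforward, put it on the exceptional divisor of $\widetilde Y$.

A term with no cap vertex has $E\cdot\beta=0$. So the vertex carrying $\sigma$ has an edge, and it contributes an invariant (2). By Proposition 4.1 this must be $R_0$.

By Lemma 4.4 we need only consider trees with one further vertex, whose curves lie in a fibre $\mathrm{Bl}_{\rm pt}\mathbb P^n$ and meet its hyperplane at infinity once. Their class is a ruling plus $ke$ with $k\ge0$. Thus $\beta=F+(k-1)e$.

If $a$ is present, it lies on the cap vertex. The dimension constraint gives $\deg a=2+2k(n-1)$. A class of degree greater than $2n$ can be represented away from the fibre, so $k\le1$. The case $k=0$ contradicts $\deg a\ge4$, and the case $k=1$ contradicts $E\cdot\beta\ne0$.

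If $a$ is absent, the dimension constraint gives $k=0$. There is exactly one ruling through the given point, and it is regular. The invariant is therefore $R_0=d$. ∎

## 5. The point class is not nilpotent

Let $\Lambda$ be the field of series $\sum c_jt^{r_j}$ with $c_j\in\mathbb Q$ and real exponents $r_j\to+\infty$. Put $H=H^{\rm ev}(P;\Lambda)$ and $A=H[[Q]]$. Give $A$ the quantum product $*$ in which a class $\beta$ has weight
$$Q^{h\cdot\beta}\,t^{\Omega_P(\beta)-(h\cdot\beta)\Omega_P(F)}.$$
This is well defined by Gromov compactness and the nonnegativity of the degree. It makes $A$ a commutative associative algebra, free of finite rank over $\Lambda[[Q]]$. Write
$$a*a'=a*_0a'+Q\,(a*_1a')+O(Q^2).$$
By the divisor axiom, $h*_0a=h\cup a$.

Let $\circ$ be the quantum product on $H_M=H^{\rm ev}(M;\Lambda)$. Put
$$q=t^\epsilon,\qquad \xi=-[E]\in H,\qquad x=i^*\xi\in H_M.$$
Unadorned powers are cup powers. The map $i^*:H\to H_M$ is surjective, because $H^*(M)$ is generated by $x$ and by classes from $B$. Also $h^n=i_*1$, because $\rho$ is birational.

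The following computation is standard (compare [Bay, M]).

**Lemma 5.1.** *The element $q^{-2}x^{\circ(2n-2)}$ is a nonzero idempotent of $H_M$. Moreover $x^{\circ j}=x^j$ for $j\le n-1$.*

*Proof.* By the divisor axiom and (★), quantum corrections to multiplication by $x$ come only from the classes $ke$. For $\langle c,c'\rangle^M_{ke}$ to be nonzero we need $\deg c+\deg c'=2(k+1)(n-1)$. Both classes must also restrict nontrivially to $E_M$. Hence $k=1$ and both have degree $2n-2$.

Two points of $E_M$ lie on a unique line, which is regular in $M$. Therefore
$$x\circ c=x\cup c-q\Big(\int_{E_M}c\Big)x.$$
It follows that $x^{\circ j}=x^j$ for $j\le n-1$, that $x^{\circ n}=-\mathrm{pt}-qx$, and that $x\circ\mathrm{pt}=0$. So $x^{\circ(n+1)}=-q\,x^{\circ2}$, and $x^{\circ2}\ne0$.

The element $q^{-2}x^{\circ(2n-2)}$ is thus a multiple of $x^{\circ 2}$ that acts as the identity on $x^{\circ2}$. This proves the claim. ∎

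**Lemma 5.2.** *There is an invertible $\mathcal S\in H_M$ such that, for all $a\in H$ and $c\in H_M$,*
$$a*_0i_*c=i_*(i^*a\circ c), \tag{4}$$
$$i^*(h*_1i_*c)=\mathcal S\circ c. \tag{5}$$

*Proof.* The class $c_1(M)$ is divisible by $n-1$ on spheres. So $M$ is semipositive and satisfies the hypothesis of (G5).

For (4), use a fibred structure that is generic on $M$, and generic cycles. A degree zero stable map meeting a cycle in $M$ lies in $M$. So the curves counted by $\langle a,i_*c,a'\rangle^P$ in degree zero are the regular spheres counted by $\langle i^*a,c,i^*a'\rangle^M$.

The linearized problem in $P$ is an extension of that in $M$ by the $\bar\partial$-operator on $\mathcal O^{\oplus n}$ with a vanishing condition at one point. The latter is a complex linear isomorphism. So the spheres are regular in $P$, with the same signs.

For (5), pair the left side with $c'\in H_M$. By the divisor axiom we obtain the weighted sum of the degree one invariants $\langle i_*c,i_*c'\rangle^P_\beta$.

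Represent the two insertions in the fibres over $z_1$ and $z_2$, where the line $L'$ through these points lies in $Z^\circ$. Every stable map being counted lies in $P|_{L'}$ and has a section class. Choose the fibred structure generically over $L'$. By (G5), in each class the constrained maps are finitely many regular sections.

The linearized problem in $P$ is an extension of that in $P|_{L'}$ by the $\bar\partial$-operator on $\mathcal O(1)^{\oplus(n-1)}$ with vanishing conditions at two points. This is again a complex linear isomorphism. So the two counts agree, and (5) follows from (G5). Our choice of weights only multiplies the Seidel element by a power of $t$. ∎

**Lemma 5.3.** *There is $u\in A$ such that*
$$\xi^{*2}*\mathrm{pt}=-d\,q^{-1}Q\,\big(h^{*n}*\xi^{*n}+Qu\big). \tag{6}$$

*Proof.* By the divisor axiom, quantum corrections to multiplication by $\xi$ involve only classes with $E\cdot\beta\ne0$. The cup products $\xi\cup\mathrm{pt}$ and $\xi\cup\varphi$ vanish.

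Apply Proposition 4.5, using the unit and divisor axioms for insertions of degrees zero and two. Since $\xi\cdot(F-e)=-1$, we get
$$\xi*_0\mathrm{pt}=0,\qquad \xi*_0\varphi=0,\qquad \xi*_1\mathrm{pt}=-d\,q^{-1}\,\mathrm{PD}(F-e).$$
We have $\mathrm{PD}(e)=-i_*(x^{n-1})$, so $\mathrm{PD}(F-e)=\varphi+i_*(x^{n-1})$. Multiplying by $\xi$ once more and using (4) gives
$$\xi^{*2}*\mathrm{pt}=-d\,q^{-1}Q\;i_*(x^{\circ n})+O(Q^2).$$
Finally $h^{*n}\equiv i_*1 \pmod Q$, so (4) gives $h^{*n}*\xi^{*n}\equiv i_*(x^{\circ n})\pmod Q$. ∎

*Proof of Theorem C.* For $y\in A$, let $\operatorname{Tr}(y)\in\Lambda[[Q]]$ be the trace of multiplication by $y$. Choose $a\in H$ with $i^*a=\mathcal S^{-1}\circ x^{\circ(n-2)}$, and put $c=\xi^{*n}*a$. Multiplying (6) by $h*a$ gives
$$\operatorname{Tr}(h*a*\xi^{*2}*\mathrm{pt})=-d\,q^{-1}Q\,\Big(\operatorname{Tr}(h^{*(n+1)}*c)+Q\operatorname{Tr}(h*a*u)\Big). \tag{7}$$
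The class $h$ is nilpotent in $A/QA$. Hence $\operatorname{Tr}(h*a*u)=O(Q)$.

Write multiplication by $h$ as $T_0+QT_1+O(Q^2)$, and multiplication by $c$ as $D+O(Q)$. The operator $T_0$ is cup product with $h$. It commutes with $D$ and satisfies $T_0^n=i_*i^*$ and $T_0^{n+1}=0$. Therefore
$$\operatorname{Tr}(h^{*(n+1)}*c)=Q\sum_{j=0}^n\operatorname{tr}(T_0^jT_1T_0^{n-j}D)+O(Q^2)=(n+1)\,Q\operatorname{tr}(T_1Di_*i^*)+O(Q^2).$$

By cyclicity, the last trace equals the trace of $i^*T_1Di_*$ on $H_M$. By (4) and (5), this operator is quantum multiplication by
$$\mathcal S\circ x^{\circ n}\circ i^*a=x^{\circ(2n-2)}.$$
By Lemma 5.1 its trace is $\kappa q^2$, where $\kappa$ is the rank of a nonzero projection. Substituting in (7),
$$\operatorname{Tr}(h*a*\xi^{*2}*\mathrm{pt})=-(n+1)\,d\,\kappa\,q\,Q^2+O(Q^3)\ne0.$$

If $\mathrm{pt}$ were nilpotent in $A$, all its multiples would have trace zero. So $\mathrm{pt}^{*k}\ne0$ for every $k$. By the splitting axiom, the coefficients of $\mathrm{pt}^{*k}$ are sums of invariants with $k$ point insertions, one further insertion, and fixed modulus. Hence $P$ has property (N). ∎

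## 6. The examples

**Lemma 6.1.** *Let $P$ be a closed symplectic manifold of positive dimension with property (N).*

1. *$P$ has a nonzero primary invariant $\langle\mathrm{pt},\mathrm{pt},a\rangle_\beta$ with $\beta\neq 0$.*
2. *$P$ is $k$-point rationally connected for every $k\ge2$.*
3. *$P\times\mathbb P^1$ has property (N), and is strongly $k$-point rationally connected for every $k\ge2$.*

*Proof.* Part 1 is the case $k=2$ of (N), together with $\mathrm{pt}\cup\mathrm{pt}=0$.

For part 2, the point class of $\overline M_{0,k+1}$ is $\psi_{k+1}^{k-2}$. Let $\bar\psi$ be the pullback of $\psi_{k+1}$ to the space of stable maps. For dual bases $\{e_\mu\}$ and $\{e^\mu\}$, the comparison of descendants and ancestors [KM] gives
$$\langle\mathrm{pt}^k,\psi^i\bar\psi^{j+1}a\rangle_\beta=\langle\mathrm{pt}^k,\psi^{i+1}\bar\psi^ja\rangle_\beta-\sum_{\mu,\ \beta_1\neq0}\langle\psi^ia,e_\mu\rangle_{\beta_1}\langle\mathrm{pt}^k,\bar\psi^je^\mu\rangle_{\beta-\beta_1}.$$
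Here $\mathrm{pt}^k$ stands for $k$ point insertions. If all invariants $\langle\mathrm{pt}^k,\psi^ia\rangle_\beta$ vanished, induction on $j$ would contradict (N).

For part 3, use the product formula. Invariants with fixed modulus multiply, and $\mathbb P^1$ has property (N). So $P\times\mathbb P^1$ has property (N).

The degree one Gromov–Witten class of $\mathbb P^1$ with $k+1$ point insertions is the point class of $\overline M_{0,k+1}$. Hence the primary invariant $\langle\mathrm{pt}^k,a\times\mathrm{pt}\rangle^{P\times\mathbb P^1}_{(\beta,1)}$ equals the corresponding fixed-modulus invariant of $P$. ∎

### Proof of Theorem B

Let $B$ be the Barlow surface [Bar]. It is simply connected and of general type, with $p_g=0$ and $K_B^2=1$. Its intersection form is $\langle1\rangle\oplus8\langle-1\rangle$.

Let $Z$ be the blow-up of $\mathbb P^2$ at eight points. Closed simply connected oriented four-manifolds with isomorphic intersection forms are homotopy equivalent [Mi]. So there is a smooth map $f:Z\to B$ of degree one.

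For $n=2$ the divisibility hypothesis is empty. By Theorem C, the blow-up $P$ of $Z\times B$ along the graph $S$ of $f$ has property (N).

For $r\ge4$, take $X=Z\times B\times(\mathbb P^1)^{r-4}$ with centre $S\times(\mathbb P^1)^{r-4}$. The blow-up is $P\times(\mathbb P^1)^{r-4}$, which has property (N) by Lemma 6.1.

Choose two points of $X$ lying over $b$ and over $b'\ne b$ in $B$. No connected union of rational curves joins them, since $b$ lies on no rational curve. By (G2), every invariant of $X$ with two point insertions vanishes.

A symplectic blow-up is a birational cobordism [HLR, §2]. The remaining assertions follow from Lemma 6.1. ∎

### Proof of Theorem A

**Lemma 6.2.** *Let $V$ be a smooth complete intersection threefold in a projective space. There is a blow-up $Z$ of $\mathbb P^3$ along a smooth curve, and a smooth map $Z\to V$ of nonzero degree.*

*Proof.* Put $b_3(V)=2g$. Let $Z$ be the blow-up of $\mathbb P^3$ along a smooth connected curve of genus $g'\ge g$. Both $V$ and $Z$ are simply connected with torsion-free homology. By Wall's splitting theorem [W, Theorem 1],
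$$V\cong V_0\,\#\,g(S^3\times S^3),\qquad Z\cong Z_0\,\#\,g'(S^3\times S^3),$$
with $H_3(V_0)=H_3(Z_0)=0$.

*Step 1: a map $\mathbb P^3\to V_0$ of nonzero degree.* By the Lefschetz theorem, $H^*(V_0;\mathbb Q)=\mathbb Q[y]/(y^4)$, where $y$ is the hyperplane class. Its classifying map $V_0\to\mathbb P^3$ is a rational homology equivalence of simply connected spaces. So $\pi_3(V_0)$ and $\pi_5(V_0)$ are finite.

Start with $u_1:\mathbb P^1\to V_0$ such that $u_1^*y\ne0$. Given $u_j:\mathbb P^j\to V_0$ with $j\in\{1,2\}$, the obstruction to extending it over $\mathbb P^{j+1}$ lies in $\pi_{2j+1}(V_0)$.

Raising the homogeneous coordinates to the $m$-th power gives a self-map of the pair $(\mathbb P^{j+1},\mathbb P^j)$ of degree $m^{j+1}$. Precomposing $u_j$ with this map multiplies the obstruction by $m^{j+1}$, so it kills the obstruction for suitable $m$. After two steps we obtain $u_3:\mathbb P^3\to V_0$ with $u_3^*y\ne0$. Its degree is nonzero because $u_3^*y^3\ne0$.

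*Step 2: a map $Z_0\to V_0$.* The class $h\in H^2(Z_0)=H^2(Z)$ defines a map $Z_0\to\mathbb P^3$ of degree one. Composing with $u_3$ gives a map $f_0:Z_0\to V_0$ of some degree $d\ne0$.

*Step 3: the remaining summands.* For a closed simply connected six-manifold $U$, let $U'$ be the complement of an open disc. Let $\partial_U\in\pi_5(U')$ be the class of the boundary sphere. Then
$$V'\simeq V_0'\vee\bigvee_{j=1}^{g}(S^3\vee S^3),\qquad \partial_V=\partial_{V_0}+\sum_{j=1}^g[a_j,b_j].$$
Here $a_j,b_j$ are the inclusions of the three-spheres, and the brackets are Whitehead products. The same description holds for $Z$, with spheres $a'_j,b'_j$ for $j\le g'$.

By cellular approximation we may assume that $f_0$ maps $Z_0'$ into $V_0'$. The relative Hurewicz theorem gives $f_{0*}\partial_{Z_0}=d\,\partial_{V_0}$.

Extend $f_0|_{Z_0'}$ to a map $Z'\to V'$ by sending $a_j'\mapsto d\,a_j$ and $b'_j\mapsto b_j$ for $j\le g$, and collapsing the other spheres. By bilinearity of the Whitehead product, $\partial_Z$ maps to $d\,\partial_V$. So the map extends over the top cell with degree $d$. Finally, approximate it by a smooth map. ∎

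Now let $G$ be a finite group. We use the Godeaux–Serre construction [Ser].

Let $G$ act on $\mathbb P^{\ell}$, with $\ell=8|G|-1$, through eight copies of the regular representation. Each eigenspace of a nontrivial element has dimension at most $4|G|$. So the locus where the action is not free has codimension at least four.

Embed $\mathbb P^\ell/G$ in a projective space by the invariant forms of a suitable degree $m\ge2$. A general linear section $B$ of dimension three misses the image of the non-free locus, and is smooth by Bertini's theorem. Its preimage $V\subset\mathbb P^\ell$ is a smooth complete intersection of $\ell-3$ hypersurfaces of degree $m$, on which $G$ acts freely. Since $V$ is simply connected, $\pi_1(B)=G$.

We have $K_V=\mathcal O\big((\ell-3)m-\ell-1\big)$. This twist is even and nonnegative, because $\ell\ge7$ is odd and $m\geq 2$. Spheres and rational curves in $B$ lift to $V$. Hence $c_1(B)$ is even on $\pi_2(B)$, and $B$ is not uniruled.

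Compose the map of Lemma 6.2 with the covering $V\to B$. Theorem C, with $n=3$, gives a blow-up $P$ of $Z\times B$ with property (N). Blowing up does not change the fundamental group, and $Z$ is simply connected. So $\pi_1(P)=G$.

By Lemma 6.1, the manifolds $P\times(\mathbb P^1)^{r-6}$ prove Theorem A. ∎

## References

- [Bar] R. Barlow, *A simply connected surface of general type with $p_g=0$*, Invent. Math. 79 (1985).
- [Bay] A. Bayer, *Semisimple quantum cohomology and blowups*, Int. Math. Res. Not. (2004).
- [Cai] J. Cai, *The quartic threefold is symplectically irrational*, arXiv:2605.29143.
- [Cam] F. Campana, *On twistor spaces of the class $\mathcal C$*, J. Differential Geom. 33 (1991).
- [CDH] B. Chen, C.-Y. Du, J. Hu, *Weighted blowup correspondence of orbifold Gromov–Witten invariants and applications*, Math. Ann. 374 (2019); arXiv:1712.01478.
- [CDW] B. Chen, C.-Y. Du, R. Wang, *Orbifold Gromov–Witten theory of weighted blowups*, arXiv:2009.06144.
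- [HLR] J. Hu, T.-J. Li, Y. Ruan, *Birational cobordism invariance of uniruled symplectic manifolds*, Invent. Math. 172 (2008).
- [HR] J. Hu, Y. Ruan, *Positive divisors in symplectic geometry*, arXiv:0802.0590.
- [HS] A. Hirschi, M. Swaminathan, *Global Kuranishi charts and a product formula in symplectic Gromov–Witten theory*, Selecta Math. 30 (2024).
- [Hu] J. Hu, *Gromov–Witten invariants of blow-ups along points and curves*, Math. Z. 233 (2000).
- [I] H. Iritani, *Quantum cohomology of blowups*, arXiv:2307.13555.
- [KM] M. Kontsevich, Yu. Manin, *Relations between the correlators of the topological sigma-model coupled to gravity*, Comm. Math. Phys. 196 (1998).
- [Lai] H.-H. Lai, *Gromov–Witten invariants of blow-ups along submanifolds with convex normal bundles*, Geom. Topol. 13 (2009).
- [LiR] T.-J. Li, Y. Ruan, *Symplectic birational geometry*, arXiv:0906.3265.
- [LMP] F. Lalonde, D. McDuff, L. Polterovich, *Topological rigidity of Hamiltonian loops and quantum homology*, Invent. Math. 135 (1999).
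- [LR] A.-M. Li, Y. Ruan, *Symplectic surgery and Gromov–Witten invariants of Calabi–Yau 3-folds*, Invent. Math. 145 (2001).
- [M] D. McDuff, *Hamiltonian $S^1$-manifolds are uniruled*, Duke Math. J. 146 (2009).
- [Mi] J. Milnor, *On simply connected 4-manifolds*, Symposium Internacional de Topología Algebraica, Mexico City, 1958.
- [MP] D. Maulik, R. Pandharipande, *A topological view of Gromov–Witten theory*, Topology 45 (2006).
- [MS] D. McDuff, D. Salamon, *$J$-holomorphic Curves and Symplectic Topology*, 2nd ed., AMS, 2012.
- [P] A. Pieloch, *Fundamental groups of rationally connected symplectic manifolds*, arXiv:2212.07882.
- [R] Y. Ruan, *Symplectic topology on algebraic 3-folds*, J. Differential Geom. 39 (1994).
- [Sei] P. Seidel, *$\pi_1$ of symplectic automorphism groups and invertibles in quantum homology rings*, Geom. Funct. Anal. 7 (1997).
- [Ser] J.-P. Serre, *Sur la topologie des variétés algébriques en caractéristique $p$*, Symposium Internacional de Topología Algebraica, Mexico City, 1958.
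- [T] Z. Tian, *Symplectic geometry of rationally connected threefolds*, Duke Math. J. 161 (2012); arXiv:1006.2486.
- [W] C. T. C. Wall, *Classification problems in differential topology V. On certain 6-manifolds*, Invent. Math. 1 (1966).
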